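\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}

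\begin{document}

\title{Comparison and vanishing for the \'etale cohomology of the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of two conjectures of Fargues on torsion \'etale sheaves on the Fargues--Fontaine curve: algebraic and adic cohomology agree, and both vanish in degrees at least three. Bartling proved the conjectures for $\ell$-torsion with $\ell\neq p$ and obtained a conditional result for $p$-torsion. Our argument is unconditional and treats all primes at once. It rests on GAGA for vector bundles, the Kummer sequence, and Tsen's theorem applied to tilts of residue fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a finite extension $E$ of $\mathbb{Q}_p$, with uniformizer $\pi$ and residue field $\mathbb{F}_q$. Fix also a complete algebraically closed non-archimedean field $F\supset\mathbb{F}_q$, with pseudo-uniformizer $\varpi$. Frobenius acts on
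\[
Y=\Spa\bigl(W_{\cO_E}(\cO_F)\bigr)\smallsetminus V(\pi[\varpi]),
\]
and the adic and algebraic Fargues--Fontaine curves are
\[
\cX=Y/\varphi^{\ZZ},\qquad X=\Proj\bigoplus_{d\geq0}\cO(Y)^{\varphi=\pi^d}.
\]
They are related by a morphism of \'etale sites $u\colon\cX_{\et}\to X_{\et}$. We write $\cF^{\ad}=u^*\cF$ for a sheaf $\cF$ on $X_{\et}$, and $K$ for the function field of $X$. Cohomology of schemes and adic spaces is \'etale cohomology; the topological space underlying $Z$ is denoted by $|Z|$.

\subsection{\'Etale cohomology of local systems on the curve}

Finite local systems on $X$ come from Galois modules over $E$, and Fargues showed that their cohomology in degrees at most two is the Galois cohomology of $E$ \cite[Thm.~3.7]{Far}. For general constructible coefficients he made two predictions.

\begin{conjecture}[{\cite[Conj.~3.11]{Far}}]\label{conj:comp}
If $\cF$ is a constructible $\ZZ/n$-module on $X_{\et}$, then $H^i(X,\cF)\simeq H^i(\cX,\cF^{\ad})$ for all $i$.
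\end{conjecture}

\begin{conjecture}[{\cite[Conj.~3.9]{Far}}]\label{conj:van}
If $\cF$ is a constructible $\ZZ/n$-module on $X_{\et}$, then $H^i(X,\cF)=0$ for $i\geq3$.
\end{conjecture}

Bartling \cite[Thm.~1.3]{Bar} proved both conjectures when $n$ is a prime different from $p$. For $n=p$ he assumed that the Zariski open subsets of the curve give ``pre-perfectoid Stein'' adic spaces. Under this hypothesis he proved that $H^i(\cX,\cF^{\ad})=0$ for $i\geq3$ and that the two conjectures are equivalent. He deduces the comparison from vanishing on both curves, together with an adic version of Gabber's theorem on Brauer groups. We know of no other proof.

\subsection{The results}

\begin{theorem}\label{thm:main}
Let $\cF$ be a torsion abelian sheaf on $X_{\et}$.
\begin{enumerate}
\item[(a)] The natural map $H^i(X,\cF)\to H^i(\cX,\cF^{\ad})$ is bijective for all $i\geq0$.
\item[(b)] Both groups are zero for $i\geq3$.
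\end{enumerate}
\end{theorem}

So both conjectures hold for every $n$. This contains all the assertions of \cite[Thm.~1.3]{Bar}, without the Stein hypothesis.

\subsubsection{The method}
Let $E_\infty$ be the cyclotomic $\ZZ_p$-extension of $E$. After adjoining $E_\infty$, the completed residue fields of $\cX$ have cohomological dimension at most one, by tilting and Tsen's theorem. Since $|\cX|$ has dimension at most one, the Kummer sequence then gives the following statement (Proposition~\ref{prop:key}). In any tower of ramified covers of $\cX$ which contains $E_\infty$, the cohomology of $\mu_n$ vanishes in degrees at least three and comes from algebraic line bundles in degree two.

We use this statement twice. In the tower of all ramified covers, line bundles become divisible, so all higher cohomology disappears. Part (a) follows by dimension shifting. In the towers that are finite over $KE_\infty$, the statement and part (a) give $\cd(KE_\infty)\leq1$. Hence $\cd(K)\leq2$, which is enough for part (b).

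\subsubsection{Relation to earlier work}
Several ingredients come from \cite{Bar}: the passage to ramified covers and GAGA for them, the cyclotomic tower, and the route to vanishing through the function field (which goes back to \cite{Far}). Most importantly, \cite[\S3.2]{Bar} kills prime-to-$p$ Brauer classes by means of the Leray spectral sequence from the \'etale to the analytic topology, as Berkovich does for curves over a field \cite{Ber}. Our contribution is to run that argument in towers containing $E_\infty$, where it works at $p$ as well, and to extract the comparison from it directly. As a result we need no gerbes, twisted sheaves, Azumaya algebras, $K$-theory, affinoid comparison theorem, diamonds, absolute purity or Stein spaces.

Proving a comparison theorem by killing classes on finite covers is a classical device; see \cite[Exp.~XII]{SGA4} and \cite{Gab}. Benoist \cite{Ben} uses it over Stein compacta, and likewise deduces a bound on the cohomological dimension of a field of meromorphic functions. Climbing a perfectoid tower to kill $p$-primary Brauer classes is an idea that appears in \cite{Ces}.

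\subsection{Outline}
Section~\ref{sec:comp} proves the comparison. The standard results we use are stated in \S\ref{ss:red}, \S\ref{ss:res} and \S\ref{ss:tower}. Section~\ref{sec:van} deduces the vanishing. No result of \cite{Bar} is used.

\section{The comparison}\label{sec:comp}

\subsection{Statement and first reduction}\label{ss:red}

We need three facts about the curve.
\begin{enumerate}
\item[(C1)] The $E$-scheme $X$ is integral, noetherian and regular of dimension one. The residue field $k(x)$ of every closed point is algebraically closed \cite[Thm.~6.5.2]{FF}.
\item[(C2)] The adic space $\cX$ is quasi-compact and quasi-separated (qcqs). It is locally noetherian, that is, covered by adic spectra of strongly noetherian Tate rings \cite[Thm.~4.10]{Ked}. There is a morphism of locally ringed spaces $\iota\colon\cX\to X$ whose fibre at a closed point $x$ is $\Spa(k(x),\cO_{k(x)})$ \cite[\S II.2]{FS}.
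\item[(C3)] (GAGA) The functor $\iota^*$ is an equivalence between the categories of vector bundles on $X$ and on $\cX$ \cite[\S8.7]{KL}, \cite[Prop.~II.2.7]{FS}.
\end{enumerate}

We also need three generalities. Let $Z$ be a qcqs locally noetherian adic space over $E$. Write $\nu\colon Z_{\et}\to|Z|$ for the projection and $\kappa(z)$ for the completed residue field at $z$.
\begin{enumerate}
\item[(H1)] The cohomology of $Z$ commutes with filtered colimits of sheaves. If $g\colon Z'\to Z$ is finite, then $g_*$ is exact, and the stalk of $g_*\cG$ at a geometric point is the sum of the stalks of $\cG$ at its lifts \cite[\S2.3, \S2.6]{Hub}.
\item[(H2)] One has $H^1(Z,\Gm)=\Pic(Z)$ and $R^1\nu_*\Gm=0$ \cite[\S2.2]{Hub}, \cite[\S8.2]{KL}.
\item[(H3)] One has $(R^b\nu_*\mu_n)_z=H^b(\kappa(z),\mu_n)$, functorially in $(Z,z)$. Indeed, the stalk is the cohomology of $\Spa(\kappa(z),\kappa(z)^+)$, which for locally constant coefficients is that of its generic point \cite[2.3.10, 2.4.6, 2.6.7]{Hub}.
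\end{enumerate}

For a scheme $S$ locally of finite type over $X$, let $S^{\ad}=S\times_X\cX$ be the adic space of \cite[Prop.~3.8]{Hub94}. On \'etale $X$-schemes this functor defines $u$. Let
\[
\Phi_{\cF}\colon R\Gamma(X,\cF)\longrightarrow R\Gamma(\cX,\cF^{\ad})
\]
be the pullback map. If $f\colon S\to X$ is finite, then $S^{\ad}$ is the relative adic spectrum of the algebra $\iota^*f_*\cO_S$. For a sheaf $\cG$ on $S$ we have $(f_*\cG)^{\ad}=f^{\ad}_*\cG^{\ad}$, because both have stalk $\bigoplus_s\cG_s$ at a geometric point $\Spa(C,C^+)\to\cX$, where $s$ runs through the lifts of $\Spec C\to X$ to $S$. Therefore
\begin{equation}\label{eq:finite}
\Phi_{f_*\cG}\ \text{ is the pullback map }\ R\Gamma(S,\cG)\to R\Gamma(S^{\ad},\cG^{\ad}).
\end{equation}

\begin{definition}
Fix an algebraic closure $\overline K$ of $K$. For a finite extension $K'\subset\overline K$ of $K$, let $X'$ be the normalization of $X$ in $K'$, and put $\cX'=(X')^{\ad}$. We call $X'$ a \emph{ramified cover}, and use the notation $K'',X'',\cX''$ in the same way.
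\end{definition}

Since $K$ has characteristic zero, $X'$ is finite and flat over $X$, and it again satisfies (C1). Call a sheaf on $X'_{\et}$ \emph{punctual} if its geometric generic stalk is zero. Sections of such a sheaf have finite support, so it is a direct sum of skyscraper sheaves at closed points. By (C1), it has no higher cohomology.

\begin{lemma}\label{lem:red}
Suppose that for all $d\geq1$,
\begin{equation}\label{eq:acyclic}
\colim_{K'\subset\overline K}H^i(\cX',\ZZ/d)=
\begin{cases}\ZZ/d& \text{if } i=0,\\ 0& \text{if } i>0.\end{cases}
\end{equation}
Then $\Phi_{\cF}$ is an isomorphism for every torsion sheaf $\cF$.
\end{lemma}

\begin{proof}
Let $D^i(\cF)$ be the $i$-th cohomology group of the cone of $\Phi_{\cF}$. The functors $D^i$ commute with filtered colimits, turn short exact sequences into long exact sequences, and vanish for $i<-1$. We first find two classes of sheaves on which all the $D^i$ vanish.

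The first class consists of the punctual sheaves. For a skyscraper sheaf the claim follows from \eqref{eq:finite}, (C1) and (C2), and we pass to direct sums.

The second class consists of the sheaves $\bar\eta_*M$, where $\bar\eta\colon\Spec\overline K\to X$ is the geometric generic point and $M$ is a torsion abelian group. Taking finite sums and filtered colimits, we may assume $M=\ZZ/d$. As $\overline K$ is algebraically closed, $R\bar\eta_*M=\bar\eta_*M$, so $R\Gamma(X,\bar\eta_*M)=M$. As the covers $f'\colon X'\to X$ are normal, $\bar\eta_*M=\colim_{K'}f'_*M$. Thus \eqref{eq:finite} and \eqref{eq:acyclic} give $R\Gamma(\cX,(\bar\eta_*M)^{\ad})=M$ as well, and $\Phi_{\bar\eta_*M}$ is the identity of $M$.

For an arbitrary torsion sheaf $\cF$, consider the exact sequence
\[
0\to\mathcal N\to\cF\to\bar\eta_*\bar\eta^*\cF\to\mathcal Q\to0 .
\]
The kernel $\mathcal N$ is punctual, so $D^i(\cF)\simeq D^i(\cF/\mathcal N)\simeq D^{i-1}(\mathcal Q)$. By induction on $i$, every $D^i$ vanishes on all torsion sheaves.
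\end{proof}

\subsection{GAGA for ramified covers}

Degrees zero and one of \eqref{eq:acyclic} only involve vector bundles.

\begin{lemma}\label{lem:gaga}
Let $f\colon X'\to X$ be a ramified cover.
\begin{enumerate}
\item[(a)] The space $\cX'$ is non-empty and connected.
\item[(b)] The map $\Pic(X')\to\Pic(\cX')$ is surjective.
\item[(c)] Every class in $H^1(\cX',\ZZ/d)$ dies on $\cX''$ for some finite extension $K''$ of $K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivalence (C3) respects tensor products. It therefore also identifies algebras, and modules over them, in the two categories of vector bundles. Put $\mathcal A=f_*\cO_{X'}$.

(a) The ring $\cO(\cX')=H^0(\cX,\iota^*\mathcal A)=H^0(X,\mathcal A)$ is a domain.

(b) Let $\mathcal L$ be a line bundle on $\cX'$. Then $f^{\ad}_*\mathcal L$ is a vector bundle on $\cX$ with an action of $\iota^*\mathcal A$. So it comes from a vector bundle on $X$ with an action of $\mathcal A$, that is, from a torsion-free coherent sheaf on $X'$. This sheaf is locally free by (C1). Its pullback to $\cX'$ is $\mathcal L$, so it has rank one.

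(c) The class is represented by a finite \'etale torsor over $\cX'$, which is finite and locally free over $\cX$. So the torsor has the form $S^{\ad}\to\cX'$, for a non-empty finite flat $X$-scheme $S$ and an $X$-morphism $S\to X'$. The generic fibre of $S$ is a non-zero finite $K'$-algebra, hence has a point over some finite extension $K''$ of $K'$. Since $S$ is finite over $X'$ and $X''$ is normal, this point extends to an $X'$-morphism $X''\to S$. Thus the torsor has a section over $\cX''$.
\end{proof}

\subsection{The residue fields}\label{ss:res}

We use the following facts about perfectoid fields.
\begin{enumerate}
\item[(P1)] The completion $\widehat E_\infty$ is perfectoid, and its tilt is $k(\!(T^{1/p^\infty})\!)$ for a finite field $k$ \cite{Win}.
\item[(P2)] Tilting is an equivalence between perfectoid fields over $\widehat E_\infty$ and perfectoid fields over $\widehat E_\infty^{\flat}$. It preserves residue fields and absolute Galois groups \cite[\S3, \S5]{Sch}.
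\end{enumerate}

\begin{lemma}\label{lem:local}
Let $X'$ be a ramified cover.
\begin{enumerate}
\item[(a)] For $z\in\cX'$, every algebraic extension $M$ of $\kappa(z)$ containing $E_\infty$ has $\cd(M)\leq1$.
\item[(b)] The spectral space $|\cX'|$ has Krull dimension at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Lift the image of $z$ in $\cX$ to a point $y\in Y$, so that $\kappa(z)$ is finite over $\kappa(y)$. Cohomological dimension does not increase in algebraic extensions, so we may assume $M=\kappa(y)E_\infty$. Let $C$ be a completed algebraic closure of $M$. Every element of $W_{\cO_E}(\cO_F)$ is a series $\sum[a_i]\pi^i$. Hence $\widehat M$ is the smallest closed subfield of $C$ containing $E_\infty$ and the values $[a](y)$ for $a\in\cO_F$.

Evaluation at $y$ gives a ring map $\cO_F=W(\cO_F)/p\to\cO_C/p$. It induces an embedding of $F$ into $C^\flat=\varprojlim_{c\mapsto c^p}C$ such that $a^\sharp=[a](y)$. By (P1) we also have $T\in\widehat E_\infty^\flat\subset C^\flat$. Let $P$ be the closure of $F(T^{1/p^\infty})$ in $C^\flat$. It is a perfectoid field containing $\widehat E_\infty^\flat$. By (P2), $P=N^\flat$ for a perfectoid field $N$ with $\widehat E_\infty\subset N\subset C$.

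We claim that $N=\widehat M$. The field $N$ contains $E_\infty$ and all the $a^\sharp$, so $\widehat M\subset N$. Conversely, the formula for addition in $C^\flat$ shows that $\varprojlim_{c\mapsto c^p}\widehat M$ is a closed perfect subfield of $C^\flat$. It contains $F$ and $T$, hence $P$. So $\widehat M$ contains $c^\sharp$ for all $c\in N^\flat$. These elements generate $N$ topologically, which proves the claim.

Write $G$ for absolute Galois groups. As $M$ is henselian, we obtain
\[
G_M\simeq G_N\simeq G_P\hookrightarrow G_{F(T^{1/p^\infty})}\simeq G_{F(T)} .
\]
The injection is given by Krasner's lemma, because $F(T^{1/p^\infty})$ is dense in $P$. Finally, $F(T)$ is either $F$ or a rational function field over $F$. By Tsen's theorem it has cohomological dimension at most one, at every prime including $p$ \cite[II, \S3]{Ser}.

(b) Denote residue fields of rank one valuations by a tilde. The field $\widetilde N=\widetilde P$ is the residue field of $F(T^{1/p^\infty})$, so it has transcendence degree at most one over $\widetilde F$. The same then holds for $\widetilde{\kappa(y)}$ and $\widetilde{\kappa(z)}$. Since $\kappa(z)^+$ contains all the $[a](y)$, its image in $\widetilde{\kappa(z)}$ is a valuation ring containing $\widetilde F$, and therefore has rank at most one. The generizations of $z$ correspond to the valuation rings between $\kappa(z)^+$ and $\kappa(z)^\circ$. So $z$ has at most one proper generization.
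\end{proof}

\subsection{Cohomology in towers of ramified covers}\label{ss:tower}

We recall two facts about spectral spaces.
\begin{enumerate}
\item[(T1)] An abelian sheaf on a spectral space of Krull dimension at most one has no cohomology in degrees at least two \cite[Cor.~4.6]{Schei}.
\item[(T2)] Let $S=\varprojlim S_j$ be a cofiltered limit of spectral spaces along spectral maps, with projections $p_j$. For a compatible system of abelian sheaves $\cG_j$ on the $S_j$, one has $\colim H^a(S_j,\cG_j)=H^a(S,\colim p_j^{-1}\cG_j)$ \cite[Tag 0A37]{Stacks}.
\end{enumerate}
Fix an $E$-embedding $E_\infty\subset\overline K$ and put $K_\infty=KE_\infty$. We write $c_1\colon\Pic\to H^2(-,\mu_n)$ for the boundary map of the Kummer sequence.

\begin{proposition}\label{prop:key}
Let $L$ be a field with $K_\infty\subset L\subset\overline K$, and let $n\geq1$. Let $K'$ run through the finite extensions of $K$ in $L$.
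\begin{enumerate}
\item[(a)] One has $\colim_{K'}H^i(\cX',\mu_n)=0$ for $i\geq3$.
\item[(b)] The map $c_1\colon\colim_{K'}\Pic(X')\to\colim_{K'}H^2(\cX',\mu_n)$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local}(b) and (T1), the Leray spectral sequence for $\nu$ has only two columns. For every abelian sheaf $\cG$ on $\cX'_{\et}$ it gives natural exact sequences
\begin{equation}\label{eq:leray}
0\to H^1(|\cX'|,R^{i-1}\nu_*\cG)\to H^i(\cX',\cG)\to H^0(|\cX'|,R^i\nu_*\cG)\to0 .
\end{equation}
We claim that
\begin{equation}\label{eq:kill}
\colim_{K'}H^a(|\cX'|,R^b\nu_*\mu_n)=0\qquad\text{for all }a\geq0,\ b\geq2 .
\end{equation}
By (T2), this colimit is the cohomology of a sheaf on $\varprojlim|\cX'|$. By (H3), the stalk of that sheaf at a point $(z')_{K'}$ is $H^b(M,\mu_n)$, where $M=\colim\kappa(z')$. The field $M$ is algebraic over each $\kappa(z')$. It contains $E_\infty$, since every element of $E_\infty$ is a global function on some $X'$. So all the stalks vanish by Lemma~\ref{lem:local}(a), and \eqref{eq:kill} follows.

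Part (a) is immediate from \eqref{eq:leray} and \eqref{eq:kill}.

For (b), let $\alpha\in H^2(\cX',\mu_n)$. By \eqref{eq:kill}, after enlarging $K'$ in $L$ we may assume that $\alpha$ maps to zero in $H^0(|\cX'|,R^2\nu_*\mu_n)$, hence also in $H^0(|\cX'|,R^2\nu_*\Gm)$. Since $R^1\nu_*\Gm=0$, the sequence \eqref{eq:leray} identifies the latter group with $H^2(\cX',\Gm)$. The Kummer sequence now shows that $\alpha$ is the Chern class of a line bundle on $\cX'$. This line bundle comes from $X'$ by Lemma~\ref{lem:gaga}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Lemma~\ref{lem:red}, it suffices to check \eqref{eq:acyclic}. The cases $i=0,1$ are Lemma~\ref{lem:gaga}(a) and (c). For $i\geq2$, choose a primitive $d$-th root of unity in $\overline K$ to identify $\ZZ/d$ with $\mu_d$ for large $K'$, and apply Proposition~\ref{prop:key} with $L=\overline K$. This settles $i\geq3$.

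For $i=2$, it remains to see that every divisor $\Delta$ on $X'$ becomes divisible by $d$ on some $X''$. For each point $x$ in the support of $\Delta$, choose a uniformizer $t_x\in K'$ at $x$. Let $K''$ be generated over $K'$ by $d$-th roots of the $t_x$. All ramification indices of $X''\to X'$ above these points are multiples of $d$, as required.
\end{proof}

\section{The vanishing}\label{sec:van}

\subsection{Passage to the generic point}

\begin{lemma}\label{lem:generic}
Let $X'$ be a ramified cover with generic point $\eta\colon\Spec K'\to X'$, and let $\cF$ be a torsion sheaf on $X'_{\et}$. Then $H^i(X',\cF)\to H^i(K',\eta^*\cF)$ is surjective for $i=2$ and bijective for $i\geq3$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the cone of $\cF\to R\eta_*\eta^*\cF$. Its cohomology sheaves are punctual. The stalk of $R^j\eta_*\eta^*\cF$ at a closed point $x$ is a Galois cohomology group of the fraction field of the henselization of $\cO_{X',x}$. This henselian discretely valued field has algebraically closed residue field of characteristic zero. So its absolute Galois group is $\widehat\ZZ$, and the stalk vanishes for $j\geq2$.

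Thus $\mathcal C$ is concentrated in degrees at most one. Since punctual sheaves have no higher cohomology, $H^i(X',\mathcal C)=0$ for $i\geq2$. The long exact sequence gives the lemma.
\end{proof}

\subsection{Cohomological dimension of the function field}

\begin{proposition}\label{prop:cd}
One has $\cd(K_\infty)\leq1$ and $\cd(K)\leq2$.
\end{proposition}

\begin{proof}
A field of characteristic zero has cohomological dimension at most one if all its finite extensions have trivial Brauer group \cite[II, \S3.1]{Ser}. So let $L\subset\overline K$ be finite over $K_\infty$, and let $\beta\in\Br(L)[n]=H^2(L,\mu_n)$.

The class $\beta$ is defined over a finite extension $K'\subset L$ of $K$. By Lemma~\ref{lem:generic}, it comes from a class $\alpha\in H^2(X',\mu_n)$. By Proposition~\ref{prop:key}(b), after enlarging $K'$ in $L$ there is a line bundle $\mathcal L$ on $X'$ such that $\alpha$ and $c_1(\mathcal L)$ have the same image in $H^2(\cX',\mu_n)$. The map $H^2(X',\mu_n)\to H^2(\cX',\mu_n)$ is injective, by Theorem~\ref{thm:main}(a) and \eqref{eq:finite}. Hence $\alpha=c_1(\mathcal L)$. As $\mathcal L$ is trivial at the generic point, $\beta=0$. This proves $\cd(K_\infty)\leq1$.

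The group $\Gal(K_\infty/K)$ is a closed subgroup of $\ZZ_p$. The Hochschild--Serre spectral sequence therefore gives
\[
\cd(K)\leq\cd(K_\infty)+\cd\bigl(\Gal(K_\infty/K)\bigr)\leq2. \qedhere
\]
\end{proof}

\subsection{Cohomological dimension of the curve}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
For $i\geq3$, Theorem~\ref{thm:main}(a), Lemma~\ref{lem:generic} and Proposition~\ref{prop:cd} give
\[
H^i(\cX,\cF^{\ad})\simeq H^i(X,\cF)\simeq H^i(K,\eta^*\cF)=0. \qedhere
\]
\end{proof}

\begin{remark}
For $\ell\neq p$ one has $\cd_\ell(\ZZ_p)=0$. The proof of Proposition~\ref{prop:cd} then gives $\cd_\ell(K)\leq1$, which recovers the bound of \cite[\S3.2]{Bar}. We do not decide whether $\cd_p(K)\leq1$; Theorem~\ref{thm:main} does not require it.
\end{remark}

\end{document}
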